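# Breaking the 4/3 barrier for girth and the 1/ℓ barrier for odd cycle-complete Ramsey numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct three families of point–line geometries of large girth from unitary groups of skew polynomial rings. Applying containers and random sampling to one family gives $r(C_\ell,K_t)\ge t^{1+9/(8\ell)}$ for every odd $\ell$ and all large $t$. Previous lower bounds had exponent $1+1/\ell+O(\ell^{-2})$. The other two families give $d$-regular graphs on $n$ vertices with girth at least $\frac32\log_{d-1}n-1$ when $d=q+1$, and at least $\frac85\log_{d-1}n-2$ when $d=q^3+1$, for every prime power $q$. The previous best constant, $4/3$, dates from the 1980s. We also improve the exponent in the Lazebnik–Ustimenko–Woldar lower bound for $\mathrm{ex}(n,C_{2k})$, for $k=8$ and all $k\ge10$.

## 1. Introduction

### 1.1 Odd cycle-complete Ramsey numbers

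The Ramsey number $r(C_\ell,K_t)$ is the least $n$ such that every $n$-vertex graph contains a cycle of length $\ell$ or an independent set of size $t$. For fixed odd $\ell$, Spencer [19] and Erdős [8] proved, respectively,
$$t^{1+\frac1{\ell-2}-o(1)}\le r(C_\ell,K_t)\le O\big(t^{1+\frac2{\ell-1}}\big).$$
Conlon, Mattheus, Mubayi and Verstraëte [7] raised the lower exponent to $10/7$ for $\ell=5$ and to $5/4$ for $\ell=7$. For larger odd $\ell$, the best previous bound is due to Campos, Jenssen, Michelen, Pfender and Sahasrabudhe [5]:
$$r(C_\ell,K_t)\ge t^{1+\frac{2}{2\ell-5}-o(1)}.\tag{1}$$
These results leave open whether the true exponent is $1+(1+o(1))/\ell$ as $\ell\to\infty$, the value given by random graphs. We show that it is not.

**Theorem 1.** *Let $\ell\ge3$ be odd and put $s=3\ell-1-2\lceil(\ell+1)/6\rceil$. There is $c_\ell>0$ such that, for all large $t$, some graph on at least*
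$$c_\ell\, t\,\big(t/\log^2t\big)^{3/s}$$
*vertices has no odd cycle of length at most $\ell$ and no independent set of size $t$. In particular, since $s\le(8\ell-4)/3$,*
$$r(C_\ell,K_t)\ge t^{1+\frac9{8\ell-4}-o(1)}.$$

The exponent $1+3/s$ exceeds the exponent in (1) for every odd $\ell\ge19$.

### 1.2 Graphs of large girth

Theorem 1 rests on type II of the following construction. A *geometry* is a finite bipartite graph whose two sides are called points and lines.

**Theorem 2.** *For every prime power $q$ and every integer $j\ge1$ there are nonempty geometries with the following parameters.*

| Type | Points per line | Lines per point | Girth at least | Number of points less than |
|---|---|---|---|---|
| I | $q+1$ | $q+1$ | $4j+2$ | $2q^{3j-\lceil j/3\rceil}$ |
| II | $q^3+1$ | $q+1$ | $4j$ | $2q^{6j-2\lceil j/3\rceil}$ |
| III | $q^3+1$ | $q^3+1$ | $4j$ | $2q^{8j-2\lceil j/4\rceil}$ |

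Types I and III improve two classical bounds.

For $d\ge3$, let $\gamma(d)$ be the limit superior of $\mathrm{girth}(G)/\log_{d-1}|V(G)|$ over $d$-regular graphs $G$ with $|V(G)|\to\infty$. The Moore bound gives $\gamma(d)\le2$, and Erdős and Sachs [9] proved $\gamma(d)\ge1$. The bound $\gamma(d)\ge4/3$ was proved by Weiss [21] for $d=3$, by Lubotzky, Phillips and Sarnak [13] and Margulis [14] for infinitely many $d$, and by Morgenstern [16] and Lazebnik, Ustimenko and Woldar [11] for degrees one more than a prime power. To my knowledge, no larger constant was known for any $d$.

**Corollary 3.** *Let $q$ be a prime power.*

1. *For $d=q^3+1$ and infinitely many $n$, there is a $d$-regular graph on $n$ vertices with girth at least $\frac85\log_{d-1}n-2$.*
2. *For $d=q+1$ the same holds with girth at least $\frac32\log_{d-1}n-1$. This includes cubic graphs.*

*Moreover, $\gamma(d)>4/3$ for every $d\ge3$, and $\liminf_{d\to\infty}\gamma(d)\ge8/5$.*

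Now fix the girth instead. The Turán number $\mathrm{ex}(n,C_{2k})$ is $O(n^{1+1/k})$ [4], and the Erdős girth conjecture asserts that graphs of girth greater than $2k$ attain this order. For general $k$, the best previous lower bound is that of [11] (see also the survey [12]). It gives $\Omega(n^{1+1/\mu_k})$ edges, where $\mu_k=(3k-3)/2$ for odd $k$ and $\mu_k=(3k-2)/2$ for even $k$.

**Corollary 4.** *For $k\ge2$, put $i=\lceil k/2\rceil$, $j=\lceil(k+1)/2\rceil$ and*
$$\lambda_k=\min\Big\{3i-\lceil i/3\rceil,\ \tfrac13\big(8j-2\lceil j/4\rceil\big)\Big\}\le\frac{5(k+2)}4 .$$
*Then $\mathrm{ex}(n,C_{2k})\ge\mathrm{ex}(n,\{C_3,C_4,\dots,C_{2k+1}\})=\Omega_k(n^{1+1/\lambda_k})$. We have $\lambda_k<\mu_k$ for $k=8$ and for all $k\ge10$.*

For example, the bound for $C_{16}$ rises from $n^{12/11}$ to $n^{11/10}$. For large $k$, the exponent rises from about $1+\frac2{3k}$ to about $1+\frac4{5k}$.

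These results do not reach the known upper bounds. The girth conjecture and the exact exponent of $r(C_\ell,K_t)$ remain open.

### 1.3 Method and credit

The proof of Theorem 1 uses the strategy behind the main construction of Axenovich, Bradač, Gishboliner, Mubayi and Weber [1]. One places a simple structure on every line of a geometry, so that the geometry excludes the forbidden configurations. One then covers all independent sets by a few small containers, and takes a random set of points that meets every container sparsely.

In [1] the geometry is a projective plane and the lines carry cliques. Here the lines carry random complete bipartite graphs, as in [7, 15, 17], and the container algorithm is that of Kleitman and Winston [10]. Given Theorem 2, the transfer theorem of [7] also yields Theorem 1 up to a logarithmic factor. We give a direct proof.

The new ingredient is the geometry that replaces the projective plane, and Corollaries 3 and 4 use only this ingredient. As in [13, 14, 16], it is a congruence quotient of a tree. Our trees are modelled on those of unitary groups in three and four variables [20]. Division algebra forms of $SU(3)$ were used to build Ramanujan bigraphs in [2, 3], and our linear generators are inspired by Cartwright and Steger [6]. None of that theory is needed below.

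The mechanism is as follows. A word of length $m$ in our generators is a noncommutative rational function of degree at most $m$ in a variable $T$. If it agrees with $1$ to order $j$ at $T=0$, unitarity forces the same agreement at $T=\infty$. So a nontrivial word with this property has $m\ge2j$. The finite quotient, however, only has to record $j$ coefficients.

Sections 2–5 prove Theorem 2, Section 6 proves Theorem 1, and Section 7 proves the corollaries. Logarithms without a base are natural.

## 2. Algebraic setup

We treat the three types together. Each is specified by a field extension $E/K$ of degree $\nu$, an automorphism $\theta$ of $E$, and an element $h$ of the ring defined below.

| Type | $K$ | $E$ | $\nu$ | $\theta(x)$ | $h$ |
|---|---|---|---|---|---|
| I | $\mathbb F_q$ | $\mathbb F_{q^3}$ | 3 | $x$ | $1$ |
| II | $\mathbb F_{q^2}$ | $\mathbb F_{q^6}$ | 3 | $x^{q^3}$ | $1$ |
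| III | $\mathbb F_{q^2}$ | $\mathbb F_{q^8}$ | 4 | $x^q$ | $\xi(T-1)$ |

In type III, $\xi\in K^\times$ is fixed with $\xi^q=-\xi$. Put $\varphi(x)=x^{|K|}$, and let $\mathrm{Tr}$ and $\mathrm{Nm}$ be the trace and norm from $E$ to $K$. All three maps commute with $\theta$. For $c\in K$ write $\bar c=\theta(c)$. Thus $\bar c=c$ in type I and $\bar c=c^q$ otherwise.

### Rings

Let $D$ be the division ring of formal Laurent series $\sum_{i\ge i_0}a_iT^i$, with $a_i\in E$ and multiplication rule $Ta=\varphi(a)T$. It contains the power series ring $\mathcal P$, the Laurent polynomial ring $R$ and the polynomial ring $R_+$.

Write $\operatorname{ord}$ for the lowest exponent of a nonzero series, and $\deg$ for the highest exponent of a nonzero Laurent polynomial. Both are additive on products. The elements of $K$ are central, and so is
$$z=T^\nu.$$

Define
$$\Big(\sum a_iT^i\Big)^\dagger=\sum T^{-i}\theta(a_i)$$
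on $R$. This map is additive, $(PQ)^\dagger=Q^\dagger P^\dagger$, and $\operatorname{ord}P^\dagger=-\deg P$. Since $(1-z)^\dagger=-z^{-1}(1-z)$, it extends to an anti-automorphism of $S=R[(1-z)^{-1}]\subset D$.

Call $g\in S^\times$ *unitary* if $g^\dagger hg=h$. The unitary elements form a group. Let $U$ be the subgroup of unitary elements in $E^\times$, and put
$$Z=\{c\in K^\times:\bar cc=1\}\subseteq U.$$
Comparing constant terms shows that $\theta(c)c=1$ for $c\in U$. Hence $U=Z$ in types I and III. In type II, $|U|=q^3+1$ and $|Z|=q+1$.

### The action on $E$

For $P=\sum a_iT^i\in R$ and $x\in E$, put $P[x]=\sum a_i\varphi^i(x)$. This defines a ring homomorphism $R\to\mathrm{End}_K(E)$. Distinct field automorphisms are linearly independent, so an element supported on a given set of $\nu$ consecutive powers of $T$ is determined by its action. Consequently the kernel of the action is $(1-z)R$.

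Checking on monomials gives
$$\mathrm{Tr}\big(\theta(P[x])\,y\big)=\mathrm{Tr}\big(\theta(x)\,P^\dagger[y]\big).\tag{2}$$

Define
$$\beta(x,y)=\mathrm{Tr}\big(\theta(x)\,h[y]\big).$$
This form is $K$-linear in $y$ and satisfies $\overline{\beta(x,y)}=\beta(y,x)$. The identity is immediate in types I and II. In type III,
$$\overline{\beta(x,y)}=-\xi\,\mathrm{Tr}\big(x^{q^2}y^{q^3}-x^{q^2}y^q\big)=\xi\,\mathrm{Tr}\big(y^q(x^{q^2}-x)\big)=\beta(y,x).$$

The radical $W$ of $\beta$ is the kernel of the action of $h$. So $W=0$ in types I and II, and $W=K$ in type III. In every case $\beta$ is nondegenerate on the three-dimensional space $E/W$.

Let $\mathcal I$ be the set of isotropic one-dimensional subspaces of $E/W$, that is, those on which $\beta$ vanishes. In types II and III, $\mathcal I$ is a Hermitian curve and $|\mathcal I|=q^3+1$. In type I, $|\mathcal I|=q+1$. Indeed, $\mathcal I$ is a nonsingular conic for odd $q$, and a projective line for even $q$, where $\beta(x,x)=(\mathrm{Tr}\,x)^2$.

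In all types,
$$\text{distinct members of }\mathcal I\text{ are not orthogonal.}\tag{3}$$
Otherwise they would span a two-dimensional subspace of $E/W$ contained in its own one-dimensional orthogonal complement.

For $u\in\mathcal I$, let $\tilde u\subset E$ be its preimage, and let $u^\perp\subset E$ be the hyperplane orthogonal to $\tilde u$. Then $(u^\perp)^\perp=\tilde u$, which has codimension one in $u^\perp$.

### A determinant

The ring $D$ is a right vector space over the commutative field $E((z))$, with basis $e_i=T^i$ for $0\le i<\nu$. Let $\rho(x)$ be the matrix of left multiplication by $x$, and put $N(x)=\det\rho(x)$. Then $N$ is multiplicative, and it maps $S$ into $E[z^{\pm1},(1-z)^{-1}]$.

For $a\in E$, the matrix $\rho(a)$ is diagonal with entries $\varphi^{-i}(a)$. The matrix $\rho(T)$ sends $e_i$ to $e_{i+1}$ for $i<\nu-1$, and sends $e_{\nu-1}$ to $e_0z$. Therefore
$$N(a)=\mathrm{Nm}(a),\qquad N(1-T)=1-z.\tag{4}$$

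If $x\in\mathcal P$ has constant term $a$, then $\rho(x)$ has entries in $E[[z]]$. Modulo $z$ it is triangular with diagonal entries $\varphi^{-i}(a)$. Hence, for $r\ge1$,
$$N(x)\equiv\mathrm{Nm}(a)\pmod z,\qquad N(1+z^rx)\equiv1+\mathrm{Tr}(a)z^r\pmod{z^{r+1}}.\tag{5}$$

In type I, $\rho(P^\dagger)$ is the transpose of $\rho(P)$ with $z$ replaced by $z^{-1}$. It suffices to check this for $P\in E$ and $P=T^{\pm1}$. So in type I,
$$N(P^\dagger)(z)=N(P)(z^{-1})\qquad(P\in R).\tag{6}$$

## 3. Generators and reduced words

Put $J=1+T+\dots+T^{\nu-1}$. It acts as $\mathrm{Tr}$, and $J(1-T)=(1-T)J=1-z$.

A *factor* is an element $A=a(1-T)b$ with $a,b\in E^\times$. It is a unit of both $\mathcal P$ and $S$, and
$$(1-z)A^{-1}=b^{-1}Ja^{-1}\in R.$$
Acting on $E$, the factor $A$ has kernel $b^{-1}K$ and image $a\ker\mathrm{Tr}$. The element $(1-z)A^{-1}$ has kernel $\operatorname{im}A$ and image $\ker A$.

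Every hyperplane of $E$ equals $a\ker\mathrm{Tr}$ for some $a$, unique up to $K^\times$. So every hyperplane is the image of a factor. Two factors with the same image differ by right multiplication by an element of $E^\times$. Two factors with the same kernel differ by left multiplication by an element of $E^\times$.

**Lemma 5.** *There is $\delta\in\mathbb F_q^\times$ such that, for every $u\in\mathcal I$, some factor $A$ satisfies*
$$\operatorname{im}A=u^\perp,\qquad\beta(A[x],A[y])=\delta\,\overline{\mathrm{Tr}\,x}\;\mathrm{Tr}\,y\quad(x,y\in E).\tag{7}$$
*For given $u$, the factors satisfying (7) form one coset $AZ$.*

*Proof.* Take any factor $A$ with image $u^\perp$. The restriction of $\beta$ to $u^\perp$ has radical $\tilde u$. So the radical of the form $\beta(A[x],A[y])$ is a hyperplane of $E$, and
$$\beta(A[x],A[y])=\delta_u\,\overline{\mathrm{Tr}(bx)}\,\mathrm{Tr}(by)$$
for some $b\in E^\times$. Here $\delta_u=\beta(w,w)\in\mathbb F_q^\times$ for some $w\in u^\perp$.

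Rescaling $b$ by an element of $K^\times$ lets us multiply $\delta_u$ by any $\bar cc$ with $c\in K^\times$. These products cover $\mathbb F_q^\times$, except in type I with $q$ odd, where they are the squares. In that case $w^\perp$ is a nondegenerate plane containing $u$, so it is a hyperbolic plane. Thus $\delta_u$ equals $-\operatorname{disc}\beta$ modulo squares, independently of $u$.

We may therefore take all $\delta_u$ equal to one value $\delta$. Replacing $A$ by $Ab^{-1}$ gives (7).

Any other factor with image $u^\perp$ is $Ac$ with $c\in E^\times$. If it satisfies (7), then $\mathrm{Tr}(cx)$ and $\mathrm{Tr}(x)$ have the same kernel, so $c\in K$. For $c\in K$, condition (7) says exactly that $\bar cc=1$. ∎

Let $\mathcal A$ be the set of factors satisfying (7) for some $u$, and denote this $u$ by $u(A)$. Then $|\mathcal A|=|\mathcal I||Z|$. Elements of $U$ act as isometries of $\beta$, so $U\mathcal A=\mathcal A$.

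Let $\Lambda\subset S^\times\cap\mathcal P^\times$ be the group generated by $U$ and all $AB^{-1}$ with $A,B\in\mathcal A$. Write $g(0)$ for the constant term of $g\in\mathcal P$.

**Lemma 6.** *Every $g\in\Lambda$ is unitary, and $N(g)=\mathrm{Nm}(g(0))\in Z$.*

*Proof.* By (2),
$$\beta(A[x],A[y])=\mathrm{Tr}\big(\theta(x)\,(A^\dagger hA)[y]\big).$$
So by (7) and the nondegeneracy of the trace form, the action of $A^\dagger hA$ does not depend on $A\in\mathcal A$. This element is supported on the $\nu$ powers $T^{-1},\dots,T^{\nu-2}$. Hence $A^\dagger hA$ itself does not depend on $A$, and every $AB^{-1}$ is unitary.

It suffices to check the second assertion on generators. For $c\in U$ it follows from (4) and $\theta(c)c=1$.

Write $A=a(1-T)b=\alpha-\alpha'T$, where $\alpha=ab$ and $\alpha'=a\varphi(b)$. By (4), $N(A)=\mathrm{Nm}(\alpha)(1-z)$. Hence $N(AB^{-1})=\mathrm{Nm}(A(0)/B(0))$.

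The lowest term of $A^\dagger hA$ is $-T^{-1}\theta(\alpha')h(0)\alpha$, so $\theta(\alpha')\alpha$ does not depend on $A$. Since $\mathrm{Nm}(\alpha')=\mathrm{Nm}(\alpha)$, neither does $\overline{\mathrm{Nm}(\alpha)}\,\mathrm{Nm}(\alpha)$. Thus $\mathrm{Nm}(A(0)/B(0))\in Z$. ∎

**Lemma 7.** *Let $A,B\in\mathcal A$ with $A\notin UB$, and put $P=(1-z)AB^{-1}\in R$. The action of $P$ has kernel $u(B)^\perp$, and its image is spanned by a vector whose class in $E/W$ spans $u(A)$.*

*Proof.* Let $\kappa$ span $\ker B$, and put $w=A[\kappa]$. If $w=0$, then $A$ and $B$ have the same kernel, so $AB^{-1}\in E^\times$. This element is unitary, so it lies in $U$, a contradiction. Hence $w\ne0$, and $P$ has image $Kw$ and kernel $\operatorname{im}B=u(B)^\perp$.

By (7), $\beta(A[x],w)=\beta(B[x],B[\kappa])=0$ for all $x$. So $w$ lies in the preimage of $u(A)$. It remains to show that $w\notin W$, which needs proof only in type III.

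Suppose, in type III, that $\operatorname{im}P=K$. Then $(1-T)P$ acts as zero, so $(1-T)P=(1-z)Q$ for some $Q\in R$. Multiplying on the left by $J$ gives $P=JQ$, that is,
$$P[x]=\mathrm{Tr}(Q[x]).$$
Since $AB^{-1}$ is unitary, $P^\dagger hP=(1-z^{-1})(1-z)h$. Substituting $hP=-(1-z)\xi Q$ gives
$$-P^\dagger\xi Q=(1-z^{-1})h.$$
The right side acts as zero. Using (2) and $P[x]\in K$, we obtain
$$0=\mathrm{Tr}\big(\theta(P[x])\,\xi\,Q[x]\big)=\xi\,\overline{P[x]}\,P[x]$$
for every $x$. Thus $P$ acts as zero, a contradiction. ∎

A *reduced word of length* $m\ge1$ is a product
$$g=A_1B_1^{-1}A_2B_2^{-1}\cdots A_mB_m^{-1},\qquad A_i,B_i\in\mathcal A,$$
in which $A_i\notin UB_i$ for all $i$, and $A_{i+1}\notin B_iZ$ for $i<m$.

**Lemma 8.** *No reduced word lies in $E$.*

*Proof.* Put $P_i=(1-z)A_iB_i^{-1}$. By Lemma 5, $u(B_i)\ne u(A_{i+1})$. By Lemma 7 and (3), each $P_i$ acts with rank one, and for $i<m$ it does not annihilate the image of $P_{i+1}$. So $(1-z)^mg=P_1\cdots P_m$ has nonzero action. If $g$ were in $E$, this element would act as zero. ∎

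## 4. Short words survive truncation

Fix $j\ge1$ and define the finite group
$$\Omega=(\mathcal P/T^j\mathcal P)^\times/Z.$$

**Proposition 9.** *If a reduced word of length $m$ has trivial image in $\Omega$, then $m\ge2j$. In type I, $m\ge2j+1$.*

*Proof.* Multiply the word by an element of $Z$ to obtain $g\in\Lambda$ with $g\equiv1\pmod{T^j}$. By Lemma 8, $g\ne1$.

*Step 1: there is a nonzero $Q\in R_+$ with $\deg Q\le m$ and $gQ\in R_+$.*

We prove this for every product of $m$ fractions $AB^{-1}$ by induction, starting with $Q=1$ for $m=0$. A scalar from $Z$ does not affect the claim.

Suppose $g=AB^{-1}g'$ and $g'Q'=P'\in R_+$, with $Q'\neq 0$ and $\deg Q'\le m-1$. By division with remainder, $R_+/BR_+$ is a one-dimensional right $E$-vector space. The classes of $P'$ and $P'T$ are therefore dependent. So $P'L\in BR_+$ for some nonzero $L\in R_+$ of degree at most one. Take $Q=Q'L$.

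*Step 2: $m\ge2j$.*

Put $F=(g-1)Q$. This is a nonzero polynomial with $\operatorname{ord}F\ge j+\operatorname{ord}Q$. Unitarity gives $(Q+F)^\dagger h(Q+F)=Q^\dagger hQ$, and hence
$$Q^\dagger hF=-F^\dagger h\,gQ.$$
Compare lowest exponents, using $\operatorname{ord}g=0$. This gives $-\deg Q+\operatorname{ord}F=-\deg F+\operatorname{ord}Q$. Therefore
$$m\ge\deg Q=\deg F+\operatorname{ord}F-\operatorname{ord}Q\ge2\operatorname{ord}F-\operatorname{ord}Q\ge2j.\tag{8}$$

*Step 3: equality is impossible in type I.*

If $m=2j$, then (8) forces $\deg F=\operatorname{ord}F$. So $F$ is a monomial, and hence a unit of $R$. Then $Y=QF^{-1}\in R$ satisfies $(g-1)Y=1$, that is, $gY=Y+1$. Since $h=1$, unitarity gives $(Y+1)^\dagger(Y+1)=Y^\dagger Y$. Thus
$$Y+Y^\dagger+1=0.$$
As $\theta$ is the identity, $Y$ and $Y^\dagger$ have the same coefficient of $T^0$. For even $q$ this is already a contradiction.

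For odd $q$, we have $gY=-Y^\dagger$. Lemma 6 gives $N(g)=1$, and $N(-1)=-1$ because $\nu=3$. By (6),
$$N(Y)(z)=-N(Y)(z^{-1}),$$
so $N(Y)$ vanishes at $z=-1$. But $N(g-1)N(Y)=1$ in $E[z^{\pm1},(1-z)^{-1}]$, and evaluation at $z=-1$ is defined on this ring. This is a contradiction. ∎

## 5. Proof of Theorem 2

Let $G$ and $\bar U$ be the images of $\Lambda$ and $U$ in $\Omega$. We use the same letters for factors and their images. Since $AB^{-1}\in\Lambda$ for all $A,B\in\mathcal A$, the coset $GA\subset\Omega$ does not depend on $A\in\mathcal A$. Define a geometry as follows.

- The points are the elements of this coset.
- The lines are the cosets $g\bar U$ with $g\in G$.
- The line $g\bar U$ is incident with the points $gA$ for $A\in\mathcal A$.

Incidence does not depend on the representative $g$, because $U\mathcal A=\mathcal A$.

**Degrees.** Suppose $A,B\in\mathcal A$ have the same image in $\Omega$. By Proposition 9 the word $AB^{-1}$ is not reduced, so $AB^{-1}\in U$. Its image is trivial, so it lies in $Z$. Thus $\mathcal A/Z$ embeds in $\Omega$, and every line has exactly $|\mathcal I|$ points.

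The lines through a point $y$ are $yA^{-1}\bar U$ for $A\in\mathcal A$. By the embedding just proved, $A$ and $B$ give the same line exactly when $A\in UB$. So every point is on $|\mathcal I||Z|/|U|$ lines. This number is $q+1$ in types I and II, and $q^3+1$ in type III.

**Girth.** Consider a cycle $L_0,y_1,L_1,\dots,y_m,L_m=L_0$ of length $2m$, where the $L_i$ are lines. Choose representatives $g_i\in L_i$ with $g_m=g_0$. Choose $A_i,B_i\in\mathcal A$ with
$$y_i=g_{i-1}A_i=g_iB_i.$$
Then $g_i=g_{i-1}A_iB_i^{-1}$, so $A_1B_1^{-1}\cdots A_mB_m^{-1}$ has trivial image in $\Omega$.

Since $L_{i-1}\ne L_i$, we have $A_i\notin UB_i$. Since $y_i\ne y_{i+1}$, we have $A_{i+1}\notin B_iZ$. The word is therefore reduced. Proposition 9 gives $2m\ge4j$, and $2m\ge4j+2$ in type I.

**Size.** There are $|G|$ points. For $i\ge1$, let $\Lambda_i$ be the subgroup of elements of $\Lambda$ that are congruent modulo $T^i$ to an element of $Z$. Then $G\cong\Lambda/\Lambda_j$.

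By Lemma 6, taking constant terms embeds $\Lambda/\Lambda_1$ in $\mathrm{Nm}^{-1}(Z)/Z$. This group has order $(|E|-1)/(|K|-1)$.

For $i\ge1$, the map
$$c(1+aT^i+\cdots)\longmapsto a\qquad(c\in Z)$$
embeds $\Lambda_i/\Lambda_{i+1}$ in the additive group of $E$. If $\nu$ divides $i$, then (5) and the constancy of $N(g)$ force $\mathrm{Tr}(a)=0$. In that case the image has at most $|E|/|K|$ elements. Hence
$$|G|\le\frac{|E|-1}{|K|-1}\cdot\frac{|E|^{j-1}}{|K|^{\lfloor(j-1)/\nu\rfloor}}<\frac{2|E|^j}{|K|^{\lceil j/\nu\rceil}}.\tag{9}$$
Substituting the three choices of $E/K$ proves Theorem 2. ∎

*Remark.* In type I with $j=1$, the graph is $(q+1)$-regular, has girth at least 6, and by (9) has at most $q^2+q+1$ vertices on each side. So the first member of this family is the incidence graph of a projective plane.

## 6. Proof of Theorem 1

Fix $\ell$ and put $j=(\ell+1)/2$, so that $6j-2\lceil j/3\rceil=s+4$. Let $\varepsilon>0$ be sufficiently small in terms of $\ell$, and let $t$ be large. Let $q$ be the largest power of 2 with
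$$q^s\le\varepsilon t/\log^2t.$$

Take disjoint copies of the type II geometry so that the total number $v$ of points satisfies $2q^{s+4}\le v\le4q^{s+4}$. Every point is on $a=q+1$ lines, every line has $b=q^3+1$ points, and the girth is at least $2\ell+2$. There are $va/b$ lines. Put
$$M=\lceil2v/b\rceil=\Theta(q^{s+1}).$$

**Step 1: a bipartite graph on each line.** Give every incident pair $(x,L)$ an independent uniform label $\chi(x,L)\in\mathbb F_2$. Define a graph $\Gamma$ on the points by joining $x$ and $y$ when they lie on a common line $L$ and $\chi(x,L)\ne\chi(y,L)$.

A cycle of length $m\le\ell$ in $\Gamma$ gives a closed walk of length $2m$ in the incidence graph. By the girth bound, the edges of this walk form a tree. Each is therefore traversed an even number of times, so the labels along the walk sum to zero. On the other hand, each edge of the cycle contributes $1$ to this sum. Thus $m$ is even, and $\Gamma$ has no odd cycle of length at most $\ell$.

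**Step 2: large sets span many edges.** Fix a set $X$ of $M$ points. On each line $L$, choose $\lfloor|X\cap L|/2\rfloor$ disjoint pairs of points of $X$. All these pairs are distinct, and their number is at least
$$\tfrac12(aM-va/b)\ge aM/4.$$
They are edges of $\Gamma$ independently, each with probability $1/2$. By Hoeffding's inequality, $X$ spans fewer than $aM/16$ edges with probability at most $e^{-aM/32}$.

There are at most $(ev/M)^M\le(2b)^M$ choices of $X$, and $a>32\log(2b)$ for large $q$. So we may fix the labels so that every $M$-set spans at least $aM/16$ edges.

Put $\eta=a/(8M)\le1$. By averaging over $M$-subsets, every set $X$ with $|X|\ge M$ induces average degree at least $\eta(|X|-1)$. A vertex of maximum degree in $\Gamma[X]$ therefore has at least $\eta|X|$ vertices of $X$ in its closed neighbourhood.

**Step 3: containers.** Fix an ordering of the points. Given an independent set $I$, start with $X=V(\Gamma)$ and $\Phi=\varnothing$. While $|X|\ge M$, take the first vertex $x$ of maximum degree in $\Gamma[X]$ and do the following.

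- If $x\notin I$, delete $x$ from $X$.
- If $x\in I$, add $x$ to $\Phi$, and delete $x$ and its neighbours from $X$.

At the end, $\Phi\subseteq I\subseteq\Phi\cup X$ and $|X|<M$. The final set $X$ is determined by $\Phi$, because the algorithm makes the same choices on input $\Phi$ as on input $I$.

Each addition to $\Phi$ multiplies $|X|$ by at most $1-\eta$. Since $v/b<M$, it follows that
$$|\Phi|\le r:=\lceil\eta^{-1}\log b\rceil=O(q^s\log q).$$
Thus $r\log(v+1)=O_\ell(q^s\log^2q)$, which is at most $t$ by the choice of $\varepsilon$.

We also have $t\le M/2$ for large $t$, because $M=\Theta_\ell(qt/\log^2t)$ and $q=t^{1/s-o(1)}$. So the number of independent $t$-sets in $\Gamma$ is at most
$$\sum_{i\le r}\binom vi\binom M{t-i}\le(v+1)^r\binom Mt\le\Big(\frac{e^2M}{t}\Big)^t.$$

**Step 4: sampling.** Keep each point independently with probability $p=t/(e^2M)$. The expected number of surviving independent $t$-sets is at most 1. Delete one vertex from each of them. Some outcome leaves an induced subgraph of $\Gamma$ with no independent $t$-set and at least
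$$pv-1=\Omega(tb)=\Omega_\ell\Big(t\,(t/\log^2t)^{3/s}\Big)$$
vertices. By Step 1 it has no odd cycle of length at most $\ell$. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 3.** The type III graph is regular of degree $d=q^3+1$ and has $n\le4q^{15j/2}=4(d-1)^{5j/2}$ vertices. Its girth is at least
$$4j\ge\tfrac85\log_{d-1}(n/4)\ge\tfrac85\log_{d-1}n-2.$$
The type I graph is $(q+1)$-regular and has $n\le4q^{8j/3}$ vertices. Its girth is at least
$$4j+2\ge\tfrac32\log_q(n/4)+2\ge\tfrac32\log_qn-1.$$
In both families $n\to\infty$ as $j\to\infty$, since the graphs contain cycles and their girth tends to infinity.

A regular bipartite graph decomposes into perfect matchings, so it has regular spanning subgraphs of every smaller degree. Let $m=d-1$, and let $q$ be the least prime power with $q\ge m$. Type I then gives
$$\gamma(d)\ge\frac32\cdot\frac{\log m}{\log q}.$$
This exceeds $4/3$ whenever $q<m^{9/8}$, and in particular when $q=m$.

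If $m$ is not a prime power, then $m\ge6$ and $q\le6m/5$. For $m<25$ this is checked by inspection. For $m\ge25$ it follows from Nagura's theorem [18] that there is a prime between $m$ and $6m/5$. Since $6/5<6^{1/8}$, we again have $q<m^{9/8}$.

Finally, choose a power $q$ of 2 with $m\le q^3<8m$. Type III gives $\gamma(d)\ge\frac85\log m/\log(8m)$, which tends to $8/5$. ∎

**Proof of Corollary 4.** Type I with parameter $i$ and type III with parameter $j$ both have girth at least $2k+2$. Use whichever attains the minimum in $\lambda_k$. It is $d$-regular with at most $4(d-1)^{\lambda_k}$ vertices, where $d-1$ is $q$ or $q^3$ respectively.

Given large $n$, take the largest power $q$ of 2 for which $4(d-1)^{\lambda_k}\le n$. Then $d=\Omega_k(n^{1/\lambda_k})$. Disjoint copies of the graph can cover at least half of $n$ vertices, giving at least $dn/4$ edges.

The bound on $\lambda_k$ follows from $\lambda_k\le5j/2$ and $j\le(k+2)/2$. For $k=2i$ we have $\mu_k=3i-1$, which exceeds $3i-\lceil i/3\rceil$ when $i\ge4$. For $k=2j-1$ we have $\mu_k=3j-3$, which exceeds $(8j-2\lceil j/4\rceil)/3$ when $j\ge6$. ∎
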